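\documentclass[10pt]{article}
\usepackage[a4paper, total={6.5in, 9.2in}]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcounter{step}
\newenvironment{step}[1]{\refstepcounter{step}\par\medskip\noindent
  \textbf{Step~\thestep: #1}\par\nopagebreak\noindent\ignorespaces}{\par\medskip}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Cover}{\textsc{Cover}}
\newcommand{\Relax}{\textsc{Relax}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Sweep}{\textsc{Sweep}}

\title{Directed Single Source Replacement Paths\\ Faster Than Square Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

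\begin{document}
\maketitle

\begin{abstract}
The Single Source Replacement Paths (SSRP) problem asks for the distance from a source $s$ to every vertex after the failure of any one edge. For unweighted directed graphs, the best known running times were $\Ot(m\sqrt n+n^2)$, by Chechik and Magen, and $\Ot(n^\omega)$, by Grandoni and Vassilevska Williams, where $\omega\le 9/4$ is the matrix multiplication exponent.

We give a deterministic algorithm that runs in $O(n^{2.147})$ time. Its exponent is strictly smaller than $\omega$ for every possible value $\omega>2$. No such bound was known even for a single target. We also give a deterministic combinatorial algorithm that runs in $O(m\sqrt n+n^2)$ time, with no logarithmic factors.

The main tool is a way to run many breadth first searches on one directed graph together. Up to a factor of $n^\eps$, $k$ searches cost as much as one min-plus product of a $k\times n$ matrix with an $n\times n$ Boolean matrix. In particular, exact distances from $n^{1/4}$ sources can be computed in $O(n^{2+\eps})$ time. In the other direction, we show that SSRP is at least as hard as a monotone case of this product.
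\end{abstract}

\section{Introduction}

Let $G$ be a graph with $n$ vertices and $m$ edges, and let $P$ be a shortest path from $s$ to $t$. The replacement paths (RP) problem asks, for each edge $e$ of $P$, for the distance $d(s,t,G-e)$ from $s$ to $t$ once $e$ is removed. It is the basic question about routing under one failure, and it is the main subroutine in finding the $k$ shortest simple paths \cite{RZ12}. In the single source replacement paths (SSRP) problem the target is not fixed. The input includes a shortest paths tree $K$ rooted at $s$, and the output is $d(s,t,G-e)$ for all vertices $t$ and all edges $e$ of $K$. We study this problem in unweighted directed graphs.

One line of work concerns combinatorial algorithms, that is, algorithms that avoid fast matrix multiplication. Roditty and Zwick \cite{RZ12} solved RP in $\Ot(m\sqrt n)$ time.\footnote{The $\Ot$ notation hides factors polylogarithmic in $n$.} Chechik and Cohen \cite{CC19} solved undirected SSRP in $\Ot(m\sqrt n+n^2)$ time, and Chechik and Magen \cite{CM20} achieved this bound for directed graphs. Their randomized algorithm was derandomized by Bil\`o et al.\ \cite{BCCFS22}. Harada and Izumi \cite{HI26} found a simpler randomized algorithm that also handles several sources. Very recently, Harada and Terao \cite{HT26} solved RP deterministically in $O(m\sqrt n)$ time. A polynomial improvement of the term $m\sqrt n$ by combinatorial means would contradict the combinatorial Boolean matrix multiplication conjecture \cite{VW18,CC19}.

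A second line of work allows fast matrix multiplication. Vassilevska Williams \cite{Vas11} solved RP in $\Ot(n^\omega)$ time, and Grandoni and Vassilevska Williams \cite{GV12} extended this bound to SSRP. It is now known that $\omega\le 9/4$ \cite{Ope26}. To our knowledge, the best bound for SSRP has therefore been $\Ot(\min\{m\sqrt n+n^2,\,n^\omega\})$, and nothing below $n^\omega$ was known on dense graphs even for RP.

There is reason to doubt that $n^\omega$ is the right answer. The known lower bounds encode only the product of a $\sqrt n\times n$ matrix with an $n\times n$ matrix, which is cheaper than a square product unless $\omega=2$. We show that a square product is indeed unnecessary. Write $\omega(a)$ for the exponent of multiplying an $n^a\times n$ matrix by an $n\times n$ matrix.

\begin{theorem}\label{thm:main}
Let $\xi$ be the solution of $\omega(1-\xi)=2+\xi$. For every $\eps>0$, there is a deterministic algorithm that solves SSRP on unweighted directed graphs in $O(n^{2+\xi+\eps})$ time. With the current bounds on rectangular matrix multiplication, $\xi\le(2-\sqrt2)/4$, and the running time is $O(n^{2.147})$.
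\end{theorem}

This is polynomially faster than the algorithm of \cite{CM20} whenever $m\ge n^{1.647}$. The gain over $n^\omega$ does not depend on the present state of matrix multiplication: we have $\xi\le(\omega-2)/(\omega-1)$, so $2+\xi<\omega$ whenever $\omega>2$. The value $2.147$ uses the recent bounds of Uzna\'nski \cite{Uzn26}. The older bounds of \cite{ADVXXZ25} already give $O(n^{2.213})$.

The same approach improves the combinatorial bound at every density.

\begin{theorem}\label{thm:comb}
There is a deterministic combinatorial algorithm that solves SSRP on unweighted directed graphs in $O(m\sqrt n+n^2)$ time.
\end{theorem}

Both theorems extend to vertex failures, by the usual splitting of each vertex into an edge. They also extend to undirected graphs: replace each edge by two opposite edges, and note that when a tree edge fails, no shortest path from $s$ uses its reverse. Theorem~\ref{thm:main} gives the same bound for RP and hence, by the reduction of \cite{RZ12}, an $O(kn^{2.147})$ time algorithm for the $k$ shortest simple paths.

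\subsection{Distances From Many Sources}

Our main tool concerns plain shortest paths. The \emph{Boolean min-plus product} of an integer matrix $L$ and a Boolean matrix $A$ is
\[
(L\otimes A)[i,v]=\min\{L[i,u] : A[u,v]=1\}.
\]
Let $\gamma(\kappa)$ be its exponent when $L$ is $n^\kappa\times n$ and $A$ is $n\times n$. If $A$ is an adjacency matrix, one such product advances $n^\kappa$ searches by one edge. We show that running the searches to completion costs hardly more.

\begin{theorem}\label{thm:multi}
Fix $\kappa\in[0,1]$ and $\eps>0$. In an unweighted directed graph, the distances from $O(n^\kappa)$ sources to all vertices can be computed deterministically in $O(n^{\gamma(\kappa)+\eps})$ time. The same holds for the multi-search problem of Section~\ref{sec:multidef} with $O(n^\kappa)$ labelings. The time is $O(n^{2+\eps})$ for $\kappa\le1/4$, and $O(n^{2+\xi+\eps})$ for $\kappa\le 1/2$.
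\end{theorem}

The closest earlier results are those of Kogan and Parter \cite{KP26} and of Saha, Xu and Ye \cite{SXY26}, who solve reachability from $n^\kappa$ sources in $n^{\omega(\kappa)+o(1)}$ time. The latter paper obtains this bound for distances in undirected unweighted graphs too, and it also treats acyclic graphs with small integer weights. Theorem~\ref{thm:multi} gives exact distances in arbitrary directed graphs.

We borrow several ideas. Our labelings play the role of the weight functions of \cite{CM20}. Our pivots are the modulo-layer hitting set of Harada and Terao \cite{HT26}. Our decomposition of a directed graph is a variant of the path covers of Haeupler, Jiang and Saranurak \cite{HJS25}; see also Li \cite{Li25}, and see \cite{AHW25} for the related idea of covering approximate distances by acyclic graphs. The Boolean min-plus product comes from work on node-weighted shortest paths \cite{Cha10,Yus09,AFJVX25}. The new parts are an exact search that uses each piece of a fixed decomposition only a few times, a scheduler that batches such searches, and a short reduction from SSRP to these searches.

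\subsection{The Remaining Gap}

The ideal bound for dense graphs is $n^{2+o(1)}$, the size of the output. We do not reach it, and we do not know whether it is attainable. What we prove is that the exponent of SSRP is at most $\gamma(1/2)$, and at least the exponent of the same product restricted to matrices $L$ with small entries and monotone columns (Theorem~\ref{thm:lower}). So any improvement of the general product improves SSRP, and SSRP cannot be solved in $n^{2+o(1)}$ time unless the monotone product can.

\section{Preliminaries}

We work on a word-RAM with $O(\log n)$-bit words. Hidden constants may depend on $\eps$ and $\kappa$. Graphs are directed, paths need not be simple, and $\min\emptyset=\infty$. We write $d(u,v,H)$ for the distance from $u$ to $v$ in $H$, and $H[C]$ for the subgraph induced by $C$. Dijkstra's algorithm takes $O(m+n\log n)$ time with Fibonacci heaps \cite{FT87}, and $O(n^2)$ time with an array.

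The input is a simple graph $G=(V,E)$, a source $s$ and a BFS tree $K$. We assume that every vertex is reachable from $s$, and we call $d(v)=d(s,v,G)$ the \emph{depth} of $v$. For $x\ne s$, let $e_x$ be the tree edge entering $x$, and let $K_x$ be the set of descendants of $x$, including $x$. The values to be computed are
\[
f_x(t)=d(s,t,G-e_x).
\]
If $t\notin K_x$, then the tree path to $t$ survives and $f_x(t)=d(t)$.

We take matrix multiplication exponents in characteristic zero. A Boolean product of an $n^a\times n$ matrix and an $n\times n$ matrix can then be computed deterministically in $O(n^{\omega(a)+\eps})$ time. The function $\omega(\cdot)$ is continuous, non-decreasing and convex, with $\omega(0)=2$ and $\omega(1)=\omega$, and it does not matter which of the three dimensions is $n^a$ \cite{LR83}.

\begin{lemma}[Uzna\'nski \cite{Uzn26}, extending \cite{Ope26}; see also \cite{ABZ26}]\label{lem:uzn}
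We have $\omega(a)=2$ for $0\le a\le 1/2$, and $\omega(a)\le 1+a+\frac1{4a}$ for $a\ge1/2$.
\end{lemma}

The function $x\mapsto\omega(1-x)-2-x$ is strictly decreasing. It is non-negative at $0$ and non-positive at $1/2$, so it has a unique root $\xi\in[0,1/2]$. By convexity, $2+\xi\le 2+(1-\xi)(\omega-2)$, which gives $\xi\le(\omega-2)/(\omega-1)$. By Lemma~\ref{lem:uzn}, the function is non-positive when $8x(1-x)=1$ and $x\le 1/2$, so $\xi\le(2-\sqrt2)/4<0.1465$. Interpolating instead between the bounds $\omega(0.7)\le2.152770$ and $\omega(0.8)\le2.220639$ of \cite{ADVXXZ25} gives $\xi\le0.2125$.

Formally, $\gamma(\kappa)$ is the infimum of all $\gamma\ge2$ such that $L\otimes A$ can be computed deterministically in $O(n^\gamma)$ time, where $A$ is $n\times n$, and $L$ has $n$ columns, at most $n^\kappa$ rows, and entries in $\{1,\dots,n,\infty\}$. The same bound then holds for $O(n^\kappa)$ rows. Other word-sized entries can be replaced by their ranks within the row, at the cost of sorting. The following lemma is known \cite{Cha10,Yus09,AFJVX25}, and we recall its proof.

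\begin{lemma}\label{lem:bmp}
For $\kappa,\rho\in[0,1]$ we have $\gamma(\kappa)\le\max\{\omega(\kappa+\rho),\,2+\kappa-\rho\}$. In particular, $\gamma(1/2)\le2+\xi$ and $\gamma(1/4)=2$.
\end{lemma}
\begin{proof}
Sort each row of $L$ and cut it into $\lceil n^\rho\rceil$ buckets of $O(n^{1-\rho})$ consecutive entries. Form the Boolean matrix whose rows are the indicator vectors of all buckets, and multiply it by $A$. For each row $i$ and column $v$, the result identifies the first bucket of row $i$ that contains some $u$ with $A[u,v]=1$. Scanning that bucket yields $(L\otimes A)[i,v]$. The scans take $O(n^{2+\kappa-\rho})$ time in total. For the two special cases, take $\rho=1/2-\xi$ and $\rho=1/4$, respectively.
\end{proof}

\subsection{The Multi-Search Problem}\label{sec:multidef}

Let $H$ be an unweighted directed graph on $n$ vertices. A \emph{labeling} is a function $\ell:V(H)\to\N\cup\{\infty\}$. For $C\subseteq V(H)$, the \emph{closure} of $\ell$ in $C$ is
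\[
\ell^C(v)=\min_{u\in C}\{\ell(u)+d(u,v,H[C])\},\qquad v\in C.
\]
The input to the \emph{multi-search problem} is $H$ together with $k$ labelings whose finite values are at most $2n$. The output is the closure of each labeling in $V(H)$. Distances from a source are the special case in which the source has label $0$ and all other labels are $\infty$.

\section{Overview}

\subsection{From SSRP to Multi-Search}

We cut the BFS layers into bands of about $\sqrt n$ layers, in such a way that the last layers of all bands together contain at most $\sqrt n$ vertices. These vertices are the pivots. An edge increases the depth by at most one, so a path can enter a deeper band only from a pivot. As long as it stays deeper than the band of the failure, it cannot meet the failed edge. Such an excursion can therefore be summarized by a distance from a pivot, and this distance does not depend on which edge of the band failed.

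If the target is in a deeper band than the failure, the replacement path ends with one excursion. If it is in the same band, we solve a shortest path problem inside the band, with excursions added as weighted arcs. Solving this problem separately for each failure already proves Theorem~\ref{thm:comb}.

For Theorem~\ref{thm:main}, the searches for different failures must take place in a common graph. We group the failures along heavy paths of the tree, delete all edges of a group, and search from $O(\sqrt n)$ key vertices. The deleted edges, except the failed one, are then restored in a small graph on the keys. Altogether we need $O(\log n)$ multi-search instances, each with $O(\sqrt n)$ labelings.

\subsection{Running Many Searches Together}

Advancing all searches one layer at a time is too slow, since each layer would cost a product with the whole adjacency matrix. We do two things instead.

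First, we redesign a single search. It accesses the graph only by relaxing all edges inside a set taken from a fixed family. The family has total size $\Ot(n)$, and each set is used only $O(n^\eps)$ times. The family comes from a hierarchy of clusters of small diameter. Within a short window of distances, one ordered sweep over the clusters suffices. Since the vertices of a cluster have similar distances, the cluster needs work in only a few windows.

Second, we batch the searches. Different searches reach the same cluster at unrelated times, so we let them wait for one another. If $k$ searches are waiting, then some set $F$ is requested by about $k|F|/n$ of them. One product on $H[F]$ serves all of these. This product is a scaled-down copy of the product for the whole graph, and the costs add up to that of a single large product.

\section{An $O(n^{2.147})$ Algorithm for SSRP in Unweighted Directed Graphs}

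\subsection{The Main Algorithm}

\begin{step}{Bands and Pivots}\label{step:bands}
Let $h=\lceil\sqrt n\rceil$. Choose $r\in\{0,\dots,h-1\}$ so that the set $B=\{v: d(v)\equiv r \pmod h\}$ is as small as possible. Then $|B|\le n/h\le\sqrt n$. The vertices of $B$ are the \emph{pivots}. For $j\ge0$ define
\[
V_j=\{v: r+(j-1)h<d(v)\le r+jh\},\qquad B_j=\{v:d(v)=r+jh\}.
\]
We call $V_j$ a \emph{band}, and write $V_{\le j}$ and $V_{>j}$ for the corresponding unions of bands. Note that $s\in V_0$ and $B_j=B\cap V_j$.
\end{step}

\begin{step}{Computing Excursions}\label{step:exc}
An \emph{excursion} from $b\in B_j$ is a path that starts at $b$ and has all its internal vertices in $V_{>j}$. Let $X(b,v)$ be the length of a shortest excursion from $b$ to $v$, with $X(b,b)=0$. We compute these values in three parts.

First, delete from $G$ all edges that leave a pivot. Solve multi-search in the resulting graph with one labeling for each $b\in B$, equal to $0$ at $b$, to $1$ at the out-neighbors of $b$ in $G$, and to $\infty$ elsewhere. The closure at $v$ is the length $Y(b,v)$ of a shortest path in $G$ from $b$ to $v$ with no pivot as an internal vertex.

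Second, for each $b\in B_j$, run Dijkstra's algorithm from $b$ in the complete graph on $Z_b=\{b\}\cup(B\cap V_{>j})$ with weights $Y$. Let $Y^*(b,y)$ be the distances found, and set
\begin{equation}\label{eq:exc1}
X(b,v)=\min_{y\in Z_b}\{Y^*(b,y)+Y(y,v)\}\qquad\text{for } v\in V_{>j}.
\end{equation}

Third, set
\begin{equation}\label{eq:exc2}
X(b,v)=1+\min\{X(b,u):(u,v)\in E,\ u\in\{b\}\cup V_{>j}\}\qquad\text{for } v\in V_{\le j}\setminus\{b\}.
\end{equation}
For all pivots together, \eqref{eq:exc2} is one Boolean min-plus product with the adjacency matrix of $G$.
\end{step}

\begin{step}{Segments and Local Graphs}\label{step:local}
The \emph{links} of band $j$ are weighted arcs of two kinds:
\begin{itemize}
\item every edge $(u,v)\in E$ with $u\in V_{\le j}$ and $v\in V_j$, with weight $1$;
\item every pair $(b,v)\in B_j\times V_j$ with $X(b,v)<\infty$, with weight $X(b,v)$.
\end{itemize}
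For $z\in V_j\setminus\{s\}$, let $U_z=K_z\cap V_j$. The \emph{local graph} $\Gamma_z$ has vertex set $U_z\cup\{s\}$. It has one arc for each link $(u,v)$ of band $j$ with $v\in U_z$. If the link has weight $w$ and $u\in U_z$, this arc is the link itself. If $u\notin U_z$, it is an arc $(s,v)$ of weight $d(u)+w$. Parallel arcs are kept distinct. For $x\in U_z$, the tree edge $e_x$ is a link of the first kind, and we denote its arc by $e_x$ as well.

We use the heavy path decomposition of $K$ \cite{ST83}. At each non-leaf vertex, the edge to one child with the most descendants is \emph{heavy}. All other tree edges are \emph{light}. The \emph{rank} of a vertex is the number of light edges on its tree path from $s$, and it is at most $\log_2 n$. A \emph{segment} is the vertex set of a maximal path of heavy edges inside some $V_j\setminus\{s\}$; it may be a single vertex. The segments partition $V\setminus\{s\}$. Each has at most $h$ vertices, all of the same rank. For every segment $Q$, build $\Gamma_z$ for the top vertex $z$ of $Q$.
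\end{step}

\begin{step}{Searching From the Keys}\label{step:keys}
Let $Q$ be a segment with top vertex $z$. Put $E_Q=\{e_x:x\in Q\}$. The \emph{keys} of $Q$ are the vertices of $W_Q=\{s\}\cup Q\cup(B\cap U_z)$, so $|W_Q|=O(\sqrt n)$. For $y\in W_Q$ and $v\in U_z$, let $\lambda_y(v)$ be the least weight of an arc from $y$ to $v$ in $\Gamma_z-E_Q$. Finite values of $\lambda_y$ are at most $2n$. We compute
\[
\delta_Q(y,t)=\min_{v\in U_z}\{\lambda_y(v)+d(v,t,G[U_z]-E_Q)\}\qquad\text{for } y\in W_Q,\ t\in U_z .
\]
Segments of the same rank have disjoint sets $U_z$ (Claim~\ref{cl:disjoint}), so one multi-search handles all of them. Its graph is the union of their graphs $G[U_z]-E_Q$, padded with isolated vertices. Its $i$-th labeling agrees on each $U_z$ with $\lambda_y$, where $y$ is the $i$-th key of the corresponding segment. It is $\infty$ wherever this does not define it.
\end{step}

\begin{step}{Computing $f_x(t)$ When $t$ Is in the Band of $x$}\label{step:near}
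Let $x\ne s$ lie in the segment $Q$ with top vertex $z$. Build a graph $\Pi_x$ on $W_Q$. It has an arc $(y,y')$ of weight $\delta_Q(y,y')$ for all keys $y$ and $y'\ne s$. It also has the arcs of $E_Q\setminus\{e_x\}$, with their endpoints and weights in $\Gamma_z$. Compute $\varphi_x(y)=d(s,y,\Pi_x)$ for all keys $y$. For $t\in U_z$, set
\begin{equation}\label{eq:near}
f_x(t)=\begin{cases}\varphi_x(t)&\text{if } t\in W_Q,\\ \min_{y\in W_Q}\{\varphi_x(y)+\delta_Q(y,t)\}&\text{otherwise.}\end{cases}
\end{equation}
\end{step}

\begin{step}{Computing the Remaining Values}\label{step:far}
Set $f_x(t)=d(t)$ for $t\notin K_x$. For $x\in V_j\setminus\{s\}$, the values of $f_x$ are now known on all of $V_{\le j}$, because $K_x\cap V_{\le j}=U_x\subseteq U_z$. For $t\in K_x\cap V_{>j}$, set
\begin{equation}\label{eq:far}
f_x(t)=\min_{b\in B_j}\{f_x(b)+X(b,t)\}.
\end{equation}
\end{step}

\subsection{The Multi-Search Algorithm}

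Let $H$ be the input graph, stored as an adjacency matrix, with $n\ge2$ vertices. Fix an integer constant $J\ge1$, and let
\[
c=\lceil(3n)^{1/J}\rceil,\qquad \Delta_i=c^i,\qquad \eta=1/\lceil\log_2n\rceil,\qquad\theta=\eta/6 .
\]
Steps~\ref{step:cover} and~\ref{step:hier} do not depend on the labelings.

\begin{step}{The Procedure $\Cover(C,\Delta)$}\label{step:cover}
This procedure returns a list of subsets of $C$. If $C$ is empty, the list is empty. If $|C|=1$, the list consists of $C$. Otherwise pick any $v\in C$, and let $O_i$ be the set of vertices at distance at most $i\Delta$ from $v$ in $H[C]$. Take the least $i\ge0$ with $|O_{i+1}|\le(1+\theta)|O_i|$, and put $O=O_i$ and $O^+=O_{i+1}$. Define $I$ and $I^+$ in the same way from the distances \emph{to} $v$. Return one of the following concatenations, in which all recursive calls use the same $\Delta$:
\begin{enumerate}
\item[(a)] if $|O^+|\le\frac23|C|$: \quad $\Cover(C\setminus O)$, $\Cover(O^+)$;
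\item[(b)] if $|I^+|\le\frac23|C|$: \quad $\Cover(I^+)$, $\Cover(C\setminus I)$;
\item[(c)] if neither holds: \quad $\Cover(C\setminus O)$, the single set $O^+\cap I^+$, $\Cover(O^+\setminus I)$.
\end{enumerate}
The two breadth first searches from $v$ take turns scanning one vertex each. As soon as one of them finishes and establishes (a) or (b), we abandon the other and use that case.
\end{step}

\begin{step}{Building the Hierarchy}\label{step:hier}
We build a rooted tree whose nodes, called \emph{clusters}, are vertex sets. The root is $V(H)$ and has height $J$. The children of a cluster $C$ of height $i\ge1$ are the entries of the list $\cL_C=\Cover(C,\Delta_{i-1})$, and they have height $i-1$.

The \emph{size} of a list is the sum of the sizes of its entries. Any nonempty list $\cL$ can be written as $(\cL^-,C',\cL^+)$, where $C'$ is one entry and each of $\cL^-,\cL^+$ has at most half the size of $\cL$. We split each $\cL_C$ recursively in this way. For each nonempty list $\cL$ that arises, let $F(\cL)$ be the union of its entries.

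The family $\cF$ consists of all clusters and all sets $F(\cL)$, counted with multiplicity. Let $N=\sum_{F\in\cF}|F|$.
\end{step}

\begin{step}{A Single Search}\label{step:search}
A search modifies its labeling $\ell$ only through the following operation, for $F\in\cF$:
\[
\Relax(F):\qquad \ell(v)\gets\min\bigl\{\ell(v),\ 1+\min\{\ell(u):u\in F,\ (u,v)\in E(H)\}\bigr\}\quad\text{for all $v\in F$ at once.}
\]
The search consists of the call $\Search(V(H),0)$, where the procedures are as follows.

\smallskip\noindent
$\Search(C,\tau)$, for a cluster $C$ of height $i$. If $i=0$, perform $\Relax(C)$. Otherwise perform $c$ \emph{rounds}, one for each $\tau'=\tau,\ \tau+\Delta_{i-1},\dots,\tau+(c-1)\Delta_{i-1}$, in this order. The \emph{window} of the round is $[\tau',\tau'+\Delta_{i-1})$. The round performs $\Relax(C)$ and then $\Sweep(\cL_C)$.

\smallskip\noindent
$\Sweep(\cL)$. If $\cL$ is empty, do nothing. If $\cL=(\cL^-,C',\cL^+)$, perform
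\[
\Sweep(\cL^-),\quad\Relax(F(\cL)),\quad\text{visit } C',\quad\Relax(F(\cL)),\quad\Sweep(\cL^+).
\]
To \emph{visit} $C'$, test whether some vertex of $C'$ has its label in the window of the current round. If so, call $\Search(C',\tau')$.
\end{step}

\begin{step}{Scheduling the Searches}\label{step:sched}
Start all $k$ searches, each on its own labeling. When a search reaches an operation $\Relax(F)$, it pauses and \emph{requests} $F$. Suppose that $k'\ge1$ searches are unfinished, all of them paused, and that $q_F$ of them request $F$. Choose $F$ to maximize $q_F/|F|$. Since $\sum_F q_F=k'$, we have $q_F\ge k'|F|/N$. Take exactly $\lceil k'|F|/N\rceil$ of these requests as a \emph{batch}. Serve them by one Boolean min-plus product of their labels on $F$ with the adjacency matrix of $H[F]$. Resume these searches until they pause again or finish, and repeat.
\end{step}

\section{Proof of Correctness}

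We first prove that the main algorithm is correct given correct multi-search answers, and then turn to the multi-search algorithm. Every edge $(u,v)$ satisfies $d(v)\le d(u)+1$, which gives the following.

\begin{observation}\label{obs:cross}
If an edge goes from $u\in V_{\le j}$ to a vertex of $V_{>j}$, then $u\in B_j$.
\end{observation}

\subsection{The Excursions}

\begin{claim}\label{cl:avoid}
If $x\in V_j\setminus\{s\}$, then no excursion from a vertex of $B_j$ uses $e_x$.
\end{claim}
\begin{proof}
The tail of each edge of the excursion has depth at least $r+jh$. The tail of $e_x$ has depth $d(x)-1<r+jh$.
\end{proof}

\begin{claim}
Step~\ref{step:exc} computes $X$ correctly.
\end{claim}
\begin{proof}
Let $b\in B_j$ and $v\in V_{>j}$. Cut a shortest excursion from $b$ to $v$ at its internal pivots, which all lie in $Z_b$. This shows that the right side of \eqref{eq:exc1} is at most $X(b,v)$.

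Conversely, consider a path that ends in $V_{>j}$ and has no internal pivot. By Observation~\ref{obs:cross}, the band index never increases after its first edge, so all its internal vertices are in $V_{>j}$. A finite right side of \eqref{eq:exc1} is the length of a concatenation of such paths, since a shortest path from $b$ in the graph on $Z_b$ does not return to $b$. This concatenation is an excursion from $b$ to $v$. Hence \eqref{eq:exc1} holds. Equation \eqref{eq:exc2} follows by considering the last edge of an excursion.
\end{proof}

\subsection{The Case When $t$ Is in the Band of $x$}

\begin{claim}\label{cl:local}
Let $z\in V_j\setminus\{s\}$ and $x,t\in U_z$. Then $f_x(t)=d(s,t,\Gamma_z-e_x)$.
\end{claim}
\begin{proof}
Descendants of $z$ have depth at least $d(z)$, so $K_z\cap V_{\le j}=U_z$.

Every link of band $j$ other than $e_x$ corresponds to a path of the same length in $G-e_x$. This is clear for links of the first kind, and follows from Claim~\ref{cl:avoid} for the second kind. If the tail $u$ of a link is outside $U_z$, then $u\notin K_z$, so the tree path to $u$ avoids $e_x$. Thus every arc of $\Gamma_z-e_x$ corresponds to a path in $G-e_x$ with the same endpoints and length. This gives $f_x(t)\le d(s,t,\Gamma_z-e_x)$.

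For the other inequality, let $P$ be a shortest path from $s$ to $t$ in $G-e_x$. Let $s=u_0,\dots,u_q=t$ be its vertices in $V_{\le j}$, in order, and let $u_p$ be the last of them outside $U_z$. Fix $i$ with $p\le i<q$, so that $u_{i+1}\in U_z$. The part of $P$ from $u_i$ to $u_{i+1}$ is either a single edge other than $e_x$ or, by Observation~\ref{obs:cross}, an excursion from $B_j$. In both cases there is a link $(u_i,u_{i+1})$, different from $e_x$, whose weight is at most the length of this part. The part of $P$ up to $u_p$ has length at least $d(u_p)$. The arcs of these links therefore form a path from $s$ to $t$ in $\Gamma_z-e_x$ that is no longer than $P$.
\end{proof}

\begin{claim}\label{cl:disjoint}
If $z$ and $z'$ are the top vertices of distinct segments of the same rank, then $U_z\cap U_{z'}=\emptyset$.
\end{claim}
\begin{proof}
Otherwise $z$ and $z'$ are in the same band, and one is an ancestor of the other. The tree path between them stays in this band. It has no light edge, since their ranks are equal. So they lie in the same segment, a contradiction.
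\end{proof}

\begin{claim}
The right side of \eqref{eq:near} equals $f_x(t)$.
\end{claim}
\begin{proof}
By Claim~\ref{cl:local}, it suffices to compare it with $d(s,t,\Gamma_z-e_x)$. Each finite $\delta_Q(y,t')$ is the length of a path from $y$ to $t'$ in $\Gamma_z-E_Q$. So the right side of \eqref{eq:near}, if finite, is the length of a path from $s$ to $t$ in $\Gamma_z-e_x$.

Conversely, take a shortest path from $s$ to $t$ in $\Gamma_z-e_x$ and cut it at every key. Both endpoints of an arc of $E_Q$ lie in $Q\cup\{s\}$. Hence a piece that contains such an arc consists of that arc alone, and it is an arc of $\Pi_x$. Any other piece starts at a key $y$ with an arc of $\Gamma_z-E_Q$. Its later arcs leave vertices that are not keys. Such a vertex is neither $s$ nor a pivot, so these arcs are edges of $G[U_z]-E_Q$. If the piece ends at $t'$, its length is thus at least $\delta_Q(y,t')$. Summing over the pieces shows that the right side of \eqref{eq:near} is at most the length of the path.
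\end{proof}

\subsection{The Case When $t$ Is in a Deeper Band}

\begin{claim}\label{cl:far}
Equation \eqref{eq:far} holds for all $x\in V_j\setminus\{s\}$ and $t\in V_{>j}$.
\end{claim}
\begin{proof}
By Claim~\ref{cl:avoid}, each finite term of the minimum is the length of a path from $s$ to $t$ in $G-e_x$. Conversely, let $b$ be the last vertex of $V_{\le j}$ on a shortest such path. By Observation~\ref{obs:cross}, $b\in B_j$. The part up to $b$ has length at least $f_x(b)$, and the rest is an excursion.
\end{proof}

\subsection{The Cover}

\begin{claim}\label{cl:cover}
There is $\Lambda=O(\log^2n)$ such that every list $(C_1,\dots,C_p)=\Cover(C,\Delta)$ has the following properties.
\begin{enumerate}
\item[(i)] $\sum_i|C_i|\le|C|^{1+\eta}\le2|C|$.
\item[(ii)] If $u,u'\in C_i$, then $d(u,u',H[C])\le\Lambda\Delta$.
\item[(iii)] The vertex sequence of any path in $H[C]$ with at most $\Delta$ edges can be cut into consecutive pieces $P_1,\dots,P_q$ that lie in $C_{i_1},\dots,C_{i_q}$, respectively, for some $i_1<\dots<i_q$.
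\end{enumerate}
\end{claim}
\begin{proof}
We use induction on $\nu=|C|$. The claim is trivial for $\nu\le1$, so let $\nu\ge2$. All recursive calls are on smaller sets, since $v\in O\cap I$.

(i) Since $\ln(3/2)>1/3$, we have $(1+2\theta)(2/3)^\eta\le1$. In case (a), the list has size at most
\[
(\nu-|O|)\,\nu^\eta+(1+\theta)|O|\,(2\nu/3)^\eta\le\nu^{1+\eta}.
\]
Case (b) is symmetric. In case (c), both $|O|$ and $|I|$ exceed $\frac{2\nu}{3(1+\theta)}\ge\nu/3$. So both recursive calls are on sets of size at most $2\nu/3$. The sizes of $C\setminus O$, $O^+\cap I^+$ and $O^+\setminus I$ add up to at most
\[
\nu+|O^+\setminus O|+|I^+\setminus I|\le(1+2\theta)\nu .
\]
As $2\nu/3\ge1$, the list has size at most $(1+2\theta)\nu\,(2\nu/3)^\eta\le\nu^{1+\eta}$. Finally, $\nu^\eta\le n^\eta\le2$.

(ii) Until a ball stops, each step multiplies its size by more than $1+\theta$. So $O^+$ and $I^+$ have radius at most $(1+\log_{1+\theta}n)\Delta$. Any vertex of $O^+\cap I^+$ reaches any other through $v$ within twice this radius, and we take $\Lambda=2\lceil1+\log_{1+\theta}n\rceil$. Sets returned by recursive calls satisfy the bound in an induced subgraph of $H[C]$, and hence in $H[C]$.

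(iii) The part of the path before its first vertex in $O$ lies in $C\setminus O$. The remaining part lies in $O^+$, because it has at most $\Delta$ edges. Some parts may be empty. Applying induction to the two parts settles case (a). Similarly, the part of a path up to and including its last vertex in $I$ lies in $I^+$, and the rest avoids $I$. This settles case (b). In case (c), make the first cut, and then apply the second cut to the part inside $O^+$. The three parts lie in $C\setminus O$, $O^+\cap I^+$ and $O^+\setminus I$. Apply induction to the first and the third.
\end{proof}

\subsection{The Search}

Say that $\ell$ is \emph{correct below $\tau$ on $C$} if $\ell(v)=\ell^C(v)$ for every $v\in C$ with $\ell^C(v)<\tau$. We use two simple facts.

First, for $F\subseteq C$, the operation $\Relax(F)$ does not change $\ell^C$. Labels only decrease and always satisfy $\ell\ge\ell^C$. So during a call $\Search(C,\tau)$ the function $\ell^C$ is fixed, and a label that reaches its closure value keeps it.

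Second, if $\ell$ is correct below $\tau$ on $C$, then it is correct below $\tau$ on every $C'\subseteq C$. This is because $\ell^C\le\ell^{C'}\le\ell$ on $C'$.

\begin{claim}\label{cl:search}
Let $C$ be a cluster of height $i$, and suppose that $\ell$ is correct below $\tau$ on $C$ when $\Search(C,\tau)$ is called. Then:
\begin{enumerate}
\item[(i)] when the call returns, $\ell$ is correct below $\tau+\Delta_i$ on $C$;
\item[(ii)] during the call, $\Search$ is called at most $\Lambda+1$ times on each child $C'$ of $C$, and at each call $\Search(C',\tau')$ the labeling is correct below $\tau'$ on $C'$.
\end{enumerate}
\end{claim}
\begin{proof}
Write $D=\ell^C$, and use induction on $i$. Let $i=0$. A vertex $v$ with $D(v)=\tau$ either has label $\tau$ already, or has an in-neighbor $u\in C$ with $D(u)=\tau-1$, in which case $\ell(u)=\tau-1$. So one relaxation suffices.

Let $i\ge1$ and $\Delta=\Delta_{i-1}$. For (i), we show that if $\ell$ is correct below $\tau'$ on $C$ at the start of round $\tau'$, then it is correct below $\tau'+\Delta$ at the end of that round. By the two facts above, every call made in this round satisfies the hypothesis of the claim, so induction applies to it.

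The sweep visits the children in list order. Between the visits to any two children, it relaxes a set that contains both of them. Indeed, let $\cL=(\cL^-,C',\cL^+)$ be the smallest list in the recursion that contains both children. They are not both in $\cL^-$ and not both in $\cL^+$, so one of the two operations $\Relax(F(\cL))$ comes between their visits.

Now let $D(v)$ lie in the window. At the start of the round, choose $u$ with $D(v)=\ell(u)+d(u,v,H[C])$, and take a shortest path from $u$ to $v$ in $H[C]$. Then $D(u)=\ell(u)$, and $D$ increases by exactly one along each edge of this path. Let $P$ be the suffix of the path on which $D\ge\tau'$. It has fewer than $\Delta$ edges. Its first vertex is either $u$, or has a predecessor whose $D$-value and label are both $\tau'-1$. In both cases, its label equals its $D$-value after the initial $\Relax(C)$.

Cut $P$ into pieces $P_1,\dots,P_q$ by Claim~\ref{cl:cover}(iii). Suppose that the first vertex $w$ of $P_a$ satisfies $\ell(w)=D(w)$ when the child $C'=C_{i_a}$ is visited. We have just shown this for $a=1$. This label lies in the window, so $\Search(C',\tau')$ is called. The piece $P_a$ is a path in $H[C']$, so each of its vertices $y$ satisfies $\ell^{C'}(y)\le D(y)<\tau'+\Delta$. By induction, the call ends with $\ell(y)\le D(y)$, and hence with $\ell(y)=D(y)$. If $a<q$, the edge from $P_a$ to $P_{a+1}$ is relaxed before $C_{i_{a+1}}$ is visited, so the supposition holds for $a+1$. It follows that $\ell(v)=D(v)$ at the end of the round. After all $c$ rounds we obtain (i), and we have also verified the second part of (ii).

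It remains to count the calls. If a child $C'$ is called in round $\tau'$, then some $y\in C'$ has its label in the window. We cannot have $D(y)<\tau'$, since then $\ell(y)=D(y)$. So $\tau'\le D(y)\le\ell(y)$, and $D(y)$ lies in the window too. By Claim~\ref{cl:cover}(ii), the finite values of $D$ on $C'$ differ by at most $\Lambda\Delta$. They therefore meet at most $\Lambda+1$ windows.
\end{proof}

Every labeling is correct below $0$, and every finite closure value in $V(H)$ is less than $3n\le\Delta_J$. So $\Search(V(H),0)$ ends with $\ell$ equal to the closure of the input labeling. The searches act on separate labelings, so the scheduling in Step~\ref{step:sched} does not affect their results.

\section{Running Time Analysis}

\subsection{The Multi-Search Algorithm}

\begin{claim}\label{cl:pre}
We have $n\le N=O(n\log n)$, and Steps~\ref{step:cover} and~\ref{step:hier} take $O(n^2)$ time.
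\end{claim}
\begin{proof}
We first show that $\Cover(C,\Delta)$ takes $O(\nu^2)$ time, where $\nu=|C|$. Scanning one vertex costs $O(\nu)$. In case (a), each of the two searches scans $O(|O^+|)=O(|O|)$ vertices, so the work outside the recursive calls is $O(\nu|O|)$. The squares of the sizes of the two subproblems add up to
\[
(\nu-|O|)^2+|O^+|^2\le\nu^2-2\nu|O|+\tfrac23\nu|O|+\tfrac23(1+\theta)\nu|O|\le\nu^2-\tfrac12\nu|O| .
\]
Case (b) is symmetric. In case (c), the work is $O(\nu^2)$ and the squares add up to at most $\frac89\nu^2$. In each case the work is at most a constant times the decrease in the sum of squares, which proves the bound.

By Claim~\ref{cl:cover}(i), the clusters of height $i$ have total size at most $2^{J-i}n$. As $J$ is constant, all clusters have total size $O(n)$, and all covers are computed in $O(n^2)$ time. The splitting of $\cL_C$ has depth $O(\log n)$, and the sets $F(\cL)$ at each depth have total size at most $2|C|$. Hence $N=O(n\log n)$. Since $V(H)\in\cF$, we have $N\ge n$.
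\end{proof}

\begin{claim}\label{cl:requests}
Each search requests each $F\in\cF$ at most $R=2c(\Lambda+1)^J=\Ot(n^{1/J})$ times.
\end{claim}
\begin{proof}
By Claim~\ref{cl:search}(ii), applied from the root down, $\Search$ is called at most $(\Lambda+1)^J$ times on each cluster. A member of $\cF$ is either a cluster $C$ or a set $F(\cL)$ from the splitting of one list $\cL_C$. It is requested only by calls on that cluster $C$, and at most $2c$ times in each call.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Let $k=O(n^\kappa)$, and fix $\gamma>\gamma(\kappa)$. A batch for $F$ contains at most
\[
\lceil k|F|/n\rceil=O\bigl(1+|F|^\kappa(|F|/n)^{1-\kappa}\bigr)=O(|F|^\kappa)
\]
requests. Its product therefore takes $O(|F|^\gamma)$ time, including the extraction of the adjacency matrix of $H[F]$.

Next we count the batches for $F$. Consider the period during which the number $k'$ of unfinished searches satisfies $2^i\le k'<2^{i+1}$. Fewer than $2^{i+1}$ searches take part in this period, and by Claim~\ref{cl:requests} they make fewer than $2^{i+1}R$ requests for $F$. Each batch serves at least $2^i|F|/N$ requests. So there are at most $2RN/|F|$ batches for $F$ in the period. There are $O(\log n)$ periods and $\gamma\ge2$, so all products together take time
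\[
O\Bigl(\log n\sum_{F\in\cF}\frac{RN}{|F|}\,|F|^\gamma\Bigr)
= O\Bigl(RN\,n^{\gamma-2}\log n\sum_{F\in\cF}|F|\Bigr)=\Ot(n^{\gamma+1/J}).
\]

All other work costs $\Ot(|F|)$ per request for $F$. This covers replacing labels by ranks, updating the labels, and maintaining the ratios $q_F/|F|$ in a priority queue. It also covers the test in a visit, which we charge to the request just before it. The total is $\Ot(kRN)=\Ot(n^{2+1/J})$.

Choosing $\gamma$ close to $\gamma(\kappa)$ and $J$ large gives the bound $O(n^{\gamma(\kappa)+\eps})$. The two special cases follow from Lemma~\ref{lem:bmp}.
\end{proof}

\subsection{The Main Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We go through the steps. Step~\ref{step:bands} takes linear time.

Step~\ref{step:exc} uses one multi-search with at most $\sqrt n$ labelings and one Boolean min-plus product with at most $\sqrt n$ rows. The rest of it costs $O(|B|^2+|B|n)$ per pivot, or $O(n^2)$ in total.

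In Steps~\ref{step:local} and~\ref{step:keys}, consider one of the $O(\log n)$ ranks. By Claim~\ref{cl:disjoint}, its local graphs have $O(m+n|B|)$ arcs in total. These graphs and the labelings are thus built in $O(n^2)$ time. We then run one multi-search with $O(\sqrt n)$ labelings.

In Step~\ref{step:near}, Dijkstra's algorithm on $\Pi_x$ takes $O(|W_Q|^2)=O(n)$ time for each $x$. Evaluating \eqref{eq:near} takes $O(|Q||W_Q||U_z|)=O(n|U_z|)$ time per segment. This is $O(n^2)$ per rank, again by Claim~\ref{cl:disjoint}.

In Step~\ref{step:far}, fix $t$. It has at most $h$ ancestors $x$ in each earlier band $V_j$, and \eqref{eq:far} costs $O(|B_j|)$ for each of them. This sums to $O(h|B|)=O(n)$, so the whole step takes $O(n^2)$ time.

By Theorem~\ref{thm:multi}, the total time is $O(n^{\gamma(1/2)+\eps})$ for every $\eps>0$. By Lemma~\ref{lem:bmp}, $\gamma(1/2)\le2+\xi$.
\end{proof}

\subsection{The Combinatorial Algorithm}

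\begin{proof}[Proof of Theorem~\ref{thm:comb}]
We keep Steps~\ref{step:bands} and~\ref{step:far}, which take $O(n^2)$ time, and replace the others. For each $b\in B_j$, we compute $X(b,\cdot)$ by a breadth first search from $b$ that expands only $b$ and vertices of $V_{>j}$. This takes $O(m|B|)=O(m\sqrt n)$ time in total.

Then, for every $x\neq s$, we build $\Gamma_x$ and run Dijkstra's algorithm from $s$ in $\Gamma_x-e_x$. By Claim~\ref{cl:local} with $z=x$, this gives $f_x$ on $U_x$, which is all that Step~\ref{step:far} needs. A vertex $v$ belongs to at most $h$ sets $U_x$. In each of the corresponding graphs it has at most $\deg^-_G(v)+|B|$ incoming arcs. With Fibonacci heaps, the total time is
\[
O\bigl(h\,(m+n|B|+n\log n)\bigr)=O(m\sqrt n+n^2).\qedhere
\]
\end{proof}

\section{Conditional Lower Bound From a Monotone Product}

The exponent in Theorem~\ref{thm:multi} is optimal for multi-search among deterministic algorithms. Indeed, $L\otimes A$ is a multi-search instance on the bipartite graph of $A$, with the rows of $L$ as labels on one side. For SSRP we can prove a converse for a restricted product.

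Let $p=\lceil\sqrt n\rceil$. Call a $p\times n$ matrix $L$ \emph{monotone} if its entries lie in $\{0,\dots,2p\}$ and $L[i+1,a]\le L[i,a]$ for all $i<p$ and all $a$. The construction below adapts the Boolean matrix multiplication reductions of \cite{VW18,CC19}.

\begin{theorem}\label{thm:lower}
If SSRP on unweighted directed graphs with at most $n$ vertices can be solved in $T(n)$ time, then $L\otimes A$ can be computed in $T(O(n))+O(n^2)$ time for every monotone $p\times n$ matrix $L$ and every Boolean $n\times n$ matrix $A$.
\end{theorem}
\begin{proof}
Start with a path $s=x_1\to x_2\to\dots\to x_{p+1}$. For each $i\le p$, attach a branch $x_i=y_{i,0}\to y_{i,1}\to\dots\to y_{i,3p}$ on new vertices. Add vertices $u_1,\dots,u_n$ and $v_1,\dots,v_n$. For all $i$ and $a$, add an edge from $y_{i,\,p-i+L[i,a]}$ to $u_a$. Add the edge $(u_a,v_b)$ whenever $A[a,b]=1$. The graph has $O(p^2+n)=O(n)$ vertices and is built in $O(n^2)$ time.

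The unique path from $s$ to $u_a$ that leaves from branch $i$ has length $(i-1)+(p-i+L[i,a])+1=p+L[i,a]$. The edge $(x_i,x_{i+1})$ is the only edge entering $x_{i+1}$, so it belongs to the BFS tree. When it fails, exactly the branches $1,\dots,i$ remain reachable. The distance from $s$ to $v_b$ is then
\[
p+1+\min_{i'\le i}\ \min_{a:\,A[a,b]=1}L[i',a]=p+1+(L\otimes A)[i,b],
\]
where the equality uses monotonicity. So the product can be read from the SSRP output.
\end{proof}

This contains the Boolean product of a $p\times n$ matrix $M$ with $A$ as a special case: take $L[i,a]=2(p-i)+1-M[i,a]$. By Lemma~\ref{lem:uzn}, that special case can be solved in $O(n^{2+\eps})$ time. For general monotone $L$, we know no better exponent than the value $2+\xi$ of Lemma~\ref{lem:bmp}. Any polynomial improvement of Theorem~\ref{thm:main} would also improve that bound. Whether this product, and SSRP with it, can be solved in $n^{2+o(1)}$ time remains open.

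\end{document}
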